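\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cK{\mathcal K}
\def\db{\bar\partial}
\def\eps{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}
\newtheorem{lem}{LEMMA}[section]
\newtheorem{theo}[lem]{THEOREM}
\newtheorem{prop}[lem]{PROPOSITION}

\begin{document}
\title[Complex tangencies of a corner]{The Bergman kernel and biholomorphic maps at the complex tangencies of a corner}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a complete asymptotic expansion of the Bergman kernel at any nondegenerate complex tangent point of a transversal intersection of two strictly pseudoconvex domains in $\CC^n$. Condition R fails for an open dense set of 2-jets. Nevertheless, Fefferman's mapping theorem holds for all transversal intersections of strictly pseudoconvex domains, whether or not the corners are generic.
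\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\CC^n$, $n\ge2$, be a bounded pseudoconvex domain with Bergman kernel $K_\Omega$ and Bergman projection $P_\Omega:L^2(\Omega)\to A^2(\Omega)$. Suppose that $\Omega=\{r_1<0,\ r_2<0\}$ near a boundary point $q$, where the $r_j$ are $C^\infty$, strictly plurisubharmonic, vanish at $q$, and satisfy $dr_1\wedge dr_2\ne0$. Suppose that $q$ is a complex tangent point, so that $\partial r_1\wedge\partial r_2(q)=0$. In suitable coordinates $(z,w)\in\CC^{n-1}\times\CC$ centered at $q$ we may take $r_j=R_j+O((|z|^2+|w|)^{3/2})$, where
\begin{equation}\label{E:normal}
R_1=|z|^2-\Re w,\qquad R_2=H(z)+\Re Q(z)-\Re(e^{i\theta}w).
\end{equation}
Here $0<|\theta|<\pi$, $H$ is a positive hermitian form and $Q$ is a holomorphic quadratic form. We call $q$ \emph{nondegenerate} if $\partial R_1\wedge\partial R_2\neq0$ for $z\ne0$. This is an open dense condition on $(\theta,H,Q)$.

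Put $t=z/\sqrt w$ and $y=-\frac12\arg w$. The model $\{R_1<0,R_2<0\}$ is a weighted cone over a bounded domain $L$ in $(y,t)$-space. Let $\cA\subset L^2(L)$ consist of the functions satisfying $\partial_y\psi=0$ and $\db_t\psi=0$, and let $\Pi_0$ be the orthogonal projection onto $\cA$. Define
\[
T(\lambda)=\Pi_0\,e^{-2i\lambda y}:\cA\to\cA,\qquad
\Sigma=\{\lambda\in\CC:\ T(\lambda)\text{ is not invertible}\},
\]
and set $\Sigma_+=\Sigma\cap\{\Re\lambda>0\}$ and $\Lambda=\Sigma_++\{0,1,2,\dots\}$. We express $K_\Omega(\cdot,\zeta)$ in the coordinates $(z,w)$ by the usual transformation law.

\begin{theo}\label{T:main}
Let $q$ be a nondegenerate complex tangent point.
\begin{enumerate}
\item[i)] The set $\Sigma_+$ is infinite, and is finite in each vertical strip.
\item[ii)] For every $a>0$, as $(z,w)\to q$ in $\Omega$,
\begin{multline}\label{E:main}
K_\Omega((z,w),\zeta)=\sum_{\lambda\in\Lambda,\ \Re\lambda\le a}
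w^{\frac{\lambda-n-1}2}\sum_{k=0}^{k_\lambda}(\log w)^k\,\psi_{\lambda,k}(y,t;\zeta)\\
+O\big(|w|^{\frac{a-n-1}2}\big),
\end{multline}
uniformly for $\zeta$ in compact subsets of $\Omega$. The $\psi_{\lambda,k}$ are smooth in $(y,t)$. Their restrictions to $L$ belong to $\cA$ and are antiholomorphic in $\zeta$. The expansion may be differentiated, at a cost of $|w|^{-1/2}$ for each $z$-derivative and $|w|^{-1}$ for each $w$-derivative.
\item[iii)] Each $\lambda\in\Sigma_+$ contributes a nonzero term to \eqref{E:main} for all $\zeta$ outside a proper analytic subset of $\Omega$.
\item[iv)] For an open dense set of $(\theta,H,Q)$, containing all triples with $Q=0$, some $\lambda\in\Sigma_+$ is not an integer. For these triples $K_\Omega(\cdot,\zeta)$ is not smooth at $q$ for most $\zeta$. In particular Condition R, the inclusion $P_\Omega C^\infty(\overline\Omega)\subset C^\infty(\overline\Omega)$, fails.
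\end{enumerate}
\end{theo}

The main use of Condition R is to extend biholomorphic maps to the boundary. Our second result shows that the extension exists in spite of (iv). We call a domain \emph{piecewise smooth strictly pseudoconvex} if it is the intersection of finitely many bounded strictly pseudoconvex domains whose $C^\infty$ boundaries meet real transversally. Any number of faces may meet, and their complex tangencies are unrestricted.

\begin{theo}\label{T:map}
Every biholomorphic map between piecewise smooth strictly pseudoconvex domains in $\CC^n$, $n\ge2$, extends to a $C^\infty$ diffeomorphism of the closures.
\end{theo}

Barrett and Vassiliadou \cite{BV} found the expansion for the intersection of two balls in $\CC^2$. That domain is projectively equivalent to its model and has $Q=0$, so the variables separate. Yamazaki \cite{Ya} treated the corner of a tube domain. The Fourier--Laplace method and the Toeplitz family $T(\lambda)$ follow Barrett \cite{Ba1,Ba3}, and the passage from a model to a general domain is patterned on Kondrat'ev \cite{Ko}.

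For smooth boundaries Theorem \ref{T:map} is Fefferman's theorem \cite{Fe}. For corners, Range \cite{Ra} proved H\"older extension. The results on higher regularity known to us, due to Webster \cite{We}, Forstneri\v c \cite{Fo2} and Chakrabarti--Verma \cite{CV}, assume generic corners. This excludes complex tangencies, and so excludes even two balls.

Cylindrical coordinates are introduced in \S\ref{S:geom} and the model is analyzed in \S\ref{S:model}. The expansion is derived in \S\ref{S:ker} from estimates proved in \S\ref{S:est}. The exponents are studied in \S\ref{S:exp}. Theorem \ref{T:map} is proved in \S\ref{S:map}, which is independent of the rest.

\section{Geometry near a complex tangent point}\label{S:geom}

To obtain \eqref{E:normal}, scale $r_2$ so that $\partial r_2(q)=e^{i\theta}\partial r_1(q)$, let $-w/2$ be the Levi polynomial of $r_1$, and normalize $z$ linearly. We have
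\[
\partial R_2-e^{i\theta}\partial R_1=\partial\big(H+\Re Q-e^{i\theta}|z|^2\big),
\]
and nondegeneracy says that this real-linear function of $z$ is injective. This always holds when $Q=0$. For $n=2$ it says that $q$ is an elliptic or hyperbolic point of the edge in the sense of Bishop.

Every convex combination $R$ of $R_1,R_2$ is strictly plurisubharmonic in $z$ and has $\partial R/\partial w\ne0$. Hence
\begin{equation}\label{E:pos}
i\partial\db R\ge0,\qquad i\partial\db R+i\partial R\wedge\db R>0 .
\end{equation}

For $\eps>0$ introduce coordinates $(\sigma,t)$, $\sigma=x+iy$, by
\[
z=\eps e^{-\sigma}t,\qquad w=\eps^2e^{-2\sigma},
\]
and write $\ell=(y,t)$. Then $\eps^{-2}r_j=e^{-2x}\rho_j(\ell,\eps e^{-x})$, where $\rho_j(\ell,s)$ is smooth up to $s=0$. Its value there is
\[
\rho_1(\ell)=|t|^2-\cos2y,\qquad
\rho_2(\ell)=H(t)+\Re\big(e^{-2iy}Q(t)\big)-\cos(\theta-2y).
\]
From now on $R_j=e^{-2x}\rho_j(\ell)$. The model becomes the cylinder
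\[
Z=\RR\times L,\qquad L=\{|y|<\pi/4,\ \rho_1<0,\ \rho_2<0\}.
\]
It is connected, since the fibers of the model over $z$ are sectors. Its two faces meet transversally. Since $t\neq0$ on the edge, $\partial R_1\wedge\partial R_2\ne0$ there. Thus the complex tangency has moved to $x=+\infty$.

Let $B_0$ be a small coordinate ball about $q$. On $\Omega\cap B_0$ we have $\frac9{10}|z|^2<\Re w+\frac1{10}|w|$. So $\Omega\cap B_0$ is mapped biholomorphically onto a pseudoconvex open set $Y=Y_\eps$ in the slab $\{|y|<\pi/3,\ |t|<2\}$. Norms on $Y$ and $Z$ refer to the Euclidean metric in $(\sigma,t)$, and functions are transferred unitarily by means of the Jacobian, a constant multiple of $w^{(n+1)/2}$.

The function $y^2+|t|^2$ is bounded and strictly plurisubharmonic on the slab. H\"ormander's theorem therefore solves $\db$ in $L^2$, with a fixed constant, on every pseudoconvex open subset of the slab. The same holds modulo $x\mapsto x+2\pi$, as one sees from the embedding $(e^{i\sigma},t)$.

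By transversality and a partition of unity, there is an $s$-dependent vector field $X$ in $\ell$-space with $X\rho_j=-\partial_s\rho_j$ near the $j$th closed face of $L$, $j=1,2$. Let $\phi(\ell,s)$ be its flow and put
\[
\Phi(x,\ell)=(x,\phi(\ell,\eps e^{-x})).
\]
For $\eps\le\eps_0$, $\Phi$ maps $Z\cap\{x>0\}$ diffeomorphically onto $Y\cap\{x>0\}$, and $\eps^{-2}r_j\circ\Phi=R_j$ near the $j$th face.

Let $\partial_1,\dots,\partial_n$ be the holomorphic coordinate derivatives in $(\sigma,t)$. The forms $\db R_j$ are independent on the edge. As in \cite{Ba2}, we can therefore add $(0,1)$-fields to the $\partial_i$ to get $x$-independent fields $V_i$ near $\overline Z$ with
\begin{equation}\label{E:V}
V_iR_j=0\text{ near the $j$th face},\qquad V_ig=\partial_ig\text{ for holomorphic }g.
\end{equation}

\section{The Bergman projection of the model}\label{S:model}

Write $P=P_Z$, $Z'=Z/2\pi\ZZ$ and $\delta=\min(|\rho_1|,|\rho_2|)$. We denote $L^2$-Sobolev spaces by $W^m$, and $W^\infty=\bigcap W^m$.

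\begin{lem}\label{L:hankel}
For $g\in A^2(Z')$ and smooth $\varphi=\varphi(y)$,
\[
\|(1-P_{Z'})\varphi g\|\le C\sup|\varphi'|\ \|\delta^{1/4}g\| .
\]
The constant is locally uniform in $(\theta,H,Q)$.
\end{lem}

\begin{proof}
Let $\tau_j=-\log(-\rho_j)=-\log(-R_j)-2x$, and let $\omega$ be the Euclidean K\"ahler form. By \eqref{E:pos} at $x=0$ and translation invariance,
\[
i\partial\db\tau_j\ge c\,\big(|\rho_j|^{-1}\omega+i\partial\tau_j\wedge\db\tau_j\big).
\]
So $Z'$ is pseudoconvex, and for small $\kappa>0$ the bounded function $-e^{-\kappa\tau_1}-e^{-\kappa\tau_2}$ has complex Hessian at least $c'\delta^{-1/2}\omega$. Apply H\"ormander's theorem with this weight to $g\db\varphi$.
\end{proof}

Let $\hat f(\lambda)=\int e^{\lambda x}f(x,\cdot)\,dx$. A function $f\in L^2(Z)$ is holomorphic if and only if $\hat f(\lambda)\in e^{-i\lambda y}\cA$ for almost all $\lambda\in i\RR$. For imaginary $\lambda$ the operator $T(\lambda)$ is positive and invertible, and the orthogonal projection onto $e^{-i\lambda y}\cA$ is
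\begin{equation}\label{E:Pi}
\Pi(\lambda)=e^{-i\lambda y}\,T(\lambda)^{-1}\Pi_0\,e^{-i\lambda y}.
\end{equation}
Thus $\widehat{Pf}=\Pi\hat f$. Likewise $P_{Z'}=\bigoplus_{k\in\ZZ}\Pi_k$ with $\Pi_k=\Pi(ik)$.

\begin{prop}\label{P:mero}
Each $T(\lambda)$ is Fredholm of index $0$. Formula \eqref{E:Pi} defines a meromorphic function on $\CC$ with pole set $\Sigma$. In each vertical strip $\Sigma$ is finite and $\Pi$ is bounded away from the poles. The set $\Sigma$ is invariant under $\lambda\mapsto-\bar\lambda$.
\end{prop}

\begin{proof}
Multiplication by $\delta^{1/4}$ is compact on $A^2(Z')$, by Montel's theorem. So the operators $\delta^{1/4}\Pi_k$ are compact, and their norms tend to $0$ as $|k|\to\infty$. On the range of $\Pi_k$ put $T_k(\mu)=\Pi_ke^{-2i\mu y}$. Then
\[
1-T_k(\mu)T_k(-\mu)=\Pi_ke^{-2i\mu y}(1-\Pi_k)e^{2i\mu y}.
\]
By Lemma \ref{L:hankel} this is compact, and it tends to $0$ as $|k|\to\infty$, locally uniformly in $\mu$. Since $T=T_0$ and $T(0)=1$, the first two assertions follow from the analytic Fredholm theorem. For the third, note that $T(\mu+ik)=J^*T_k(\mu)J$, where $J=e^{ky}$ maps $\cA$ onto the range of $\Pi_k$. Hence
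\[
\Pi(\mu+ik)=e^{-i\mu y}\,T_k(\mu)^{-1}\Pi_k\,e^{-i\mu y}.
\]
Finally $T(\lambda)^*=T(-\bar\lambda)$.
\end{proof}

Fix a smooth $\chi(x)$ equal to $0$ for $x\le1$ and to $1$ for $x\ge2$. Put $L^2_b=\{f:(1+e^{bx})f\in L^2(Z)\}$. For $a>0$ let $\cE_a$ consist of the functions
\begin{equation}\label{E:class}
f=\chi E+f_*,\qquad E=\sum_{\lambda\in\Lambda,\ \Re\lambda<a}\ \sum_k e^{-\lambda x}x^k\phi_{\lambda k}(\ell),
\end{equation}
where the sum is finite, $\phi_{\lambda k}\in L^2(L)$, and $f_*\in L^2_b$ for all $0<b<a$. Let $\cE_a^\infty$ be the subclass in which $\phi_{\lambda k}\in C^\infty(\overline L)$ and all derivatives of $f_*$ lie in these spaces.

\begin{lem}\label{L:class}
$P\cE_a\subset\cE_a$, and $\cE_a\cap W^\infty(Z)=\cE_a^\infty$.
\end{lem}

\begin{proof}
Take $b<a$ so large that no element of $\Lambda$ has real part in $[b,a)$. Suppose first that $f_*\in C_c^\infty(Z)$. Then $\hat f$ is meromorphic, with poles among the exponents of $E$, and decreases rapidly in vertical strips. In
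\[
Pf=\frac1{2\pi i}\int_{i\RR}e^{-\lambda x}\Pi(\lambda)\hat f(\lambda)\,d\lambda
\]
move the contour to $\Re\lambda=b$. The residues give a sum $E'$ of the form \eqref{E:class}, and Plancherel's theorem gives $Pf-\chi E'\in L^2_b$. Both depend continuously on the $\phi_{\lambda k}$ and on $f_*\in L^2_b$. The first assertion follows by density.

Now let $f\in\cE_a\cap W^\infty$, and choose $b'\in(0,b)$ larger than all $\Re\lambda$ occurring in $E$. The functions $e^{-\lambda x}x^k$ lie in a finite-dimensional translation invariant space. So for each coefficient $\phi$ and each $s\ge2$ there is $\beta_s\in L^2(s,s+1)$, of norm $O(e^{b's})$, with $\int\beta_sE\,dx=\phi$. The functions $\phi_s=\int\beta_sf\,dx$ satisfy
\[
\|\phi_s-\phi\|_{L^2}=O(e^{(b'-b)s}),\qquad \|\phi_s\|_{W^M}=O(e^{b's})\quad\text{for all }M.
\]
Interpolation with $M$ large shows that $\sum_s\|\phi_{s+1}-\phi_s\|_{W^m}<\infty$ for every $m$. Thus $\phi$ is smooth and $f_*\in W^\infty$. Interpolation on the sets $\{s<x<s+1\}$ now gives the decay of the derivatives of $f_*$.
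\end{proof}

For small $\tau>0$ the neighborhood $Z^\tau=\{|y|<\pi/3,\ \rho_1<\tau,\ \rho_2<\tau\}$ has strictly pseudoconvex faces, so it is pseudoconvex. Elements of $A^2(Z^\tau)$ restrict to $W^\infty(Z)$.

\begin{lem}\label{L:dense}
$\bigcup_\tau A^2(Z^\tau)$ is dense in $A^2(Z)$. The same holds modulo $2\pi\ZZ$.
\end{lem}

\begin{proof}
Let $g\in A^2(Z)$ be orthogonal to the union. H\"ormander's theorem gives $|(g,\psi)_Z|\le C\|g\|\,\|\db\psi\|_{Z^\tau}$ for test functions $\psi$ on the ambient space. Let $\tau\to0$. Since $Z$ is Lipschitz, these $\psi$ are dense in the graph norm of $\db$ on $Z$ (cut off, translate and mollify). So we may take $\psi=g$, and $g=0$.
\end{proof}

\section{The Bergman kernel of the intersection}\label{S:ker}

The following is proved in \S\ref{S:est}.

\begin{prop}\label{P:est}
{\rm a)} Let $f\in L^2(Y)$ vanish for $x>0$, and let $h=P_Yf$. There is a $(0,1)$-form $u$, harmonic for $x>0$, with $\|u\|\le C\|f\|$ and
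\begin{equation}\label{E:coexact}
(f-h,\psi)=(u,\db\psi)\quad\text{whenever }\psi,\db\psi\in L^2(Y).
\end{equation}
On $Z\cap\{x>1\}$, all derivatives of order $m$ of $h\circ\Phi$, and all functions $\overline V_{i_1}\cdots\overline V_{i_m}(u_j\circ\Phi)$, have $L^2$ norm at most $C_m\|f\|$. The constants are independent of $\eps\le\eps_0$.

{\rm b)} If $\beta,\beta'\in C^\infty(\overline L)$ have disjoint supports, then $\beta P\beta'$ maps $L^2(Z)$ boundedly into every $W^m(Z)$.
\end{prop}

Keep the notation of (a) and put $\eta=\chi\cdot h\circ\Phi\in W^\infty(Z)$. Call a differential operator \emph{small} if its coefficients have the form $c(\ell,\eps e^{-x})$ with $c$ smooth and $c(\ell,0)=0$. The next lemma replaces $P_Y$ by the projection of the model.

\begin{lem}\label{L:transfer}
For each integer $N\ge1$ there are small operators $A,B$ and functions $f_1,f_2\in L^2_N$, of norm at most $C_N\|f\|$, with
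\begin{equation}\label{E:fixed}
\eta=(1-P)(f_1-A\eta)+P(f_2-B\eta).
\end{equation}
\end{lem}

\begin{proof}
For holomorphic $g$ let $g_N(p,p')=\sum_{|\alpha|\le N}\partial^\alpha g(p')(p-p')^\alpha/\alpha!$. This is holomorphic in both variables, and
\begin{equation}\label{E:tele}
\frac{\partial g_N}{\partial p'_j}=\sum_{|\alpha|=N}\partial_j\partial^\alpha g(p')\,\frac{(p-p')^\alpha}{\alpha!}.
\end{equation}
The displacement $\Phi(p)-p$ and its derivatives are $O(e^{-x})$.

By the chain rule, $h_N(p,\Phi(p))=(1+A)(h\circ\Phi)(p)$ with $A$ small. By \eqref{E:tele}, $\db(1+A)\eta\in L^2_N$. The weight $C(y^2+|t|^2)-\log(1+e^{2Nx})$ is uniformly strictly plurisubharmonic for large $C$. H\"ormander's theorem gives $f_1\in L^2_N$ such that $(1+A)\eta-f_1$ is holomorphic. Hence
\begin{equation}\label{E:one}
(1-P)\big((1+A)\eta-f_1\big)=0 .
\end{equation}

Next let $g\in A^2(Z)\cap W^\infty(Z)$, and define $\tilde g$ on $Y\cap\{x>0\}$ by $\tilde g(\Phi(p))=g_N(\Phi(p),p)$. By \eqref{E:tele}, $(\db\tilde g)\circ\Phi=\sum_{|\alpha|=N+1}c_\alpha\partial^\alpha g$, where the $c_\alpha$ and their derivatives are $O(e^{-Nx})$. With $\psi=\chi\tilde g$, \eqref{E:coexact} reads
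\[
(h,\chi\tilde g)=-(u,\ \chi\db\tilde g+\tilde g\db\chi).
\]
Pull both integrals back by $\Phi$, replace $\partial^\alpha g$ by $V^\alpha g$, and move all the $V_i$ to the other factor. No boundary terms arise: on a bounded range of $x$ we may insert cutoffs $\beta(R_1/\tau)\beta(R_2/\tau)$, which by \eqref{E:V} are annihilated by the $V_i$ for small $\tau$.

The left side becomes $((1+B)\eta,g)$ with $B$ small. By Proposition \ref{P:est} the right side becomes $(f_2,g)$ with $f_2\in L^2_N$. Neither $B$ nor $f_2$ depends on $g$, so Lemma \ref{L:dense} gives $P((1+B)\eta-f_2)=0$. Add this to \eqref{E:one}.
\end{proof}

\begin{prop}\label{P:exp}
For every $a>0$, on $Y\cap\{x>2\}$,
\begin{equation}\label{E:cyl}
h=\sum_{\lambda\in\Lambda,\ \Re\lambda\le a}\ \sum_{k\le k_\lambda}e^{-\lambda\sigma}\sigma^k\psi_{\lambda k}(\ell)+O(e^{-ax}),
\end{equation}
with the same bound for each derivative of the remainder. The $\psi_{\lambda k}$ are smooth and restrict to elements of $\cA$. The coefficients and implied constants are $O(\|f\|)$, uniformly in $\eps$, and $k_\lambda$ is independent of $f$ and $\eps$.
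\end{prop}

\begin{proof}
We show by induction that $\eta\in\cE_N^\infty$ for all $N\ge1$. Small operators map $W^\infty$ functions supported in $x\ge1$ into $L^2_1\subset\cE_1$. If $\eta\in\cE^\infty_{N-1}$, then Taylor expansion of their coefficients in $\eps e^{-x}$ shows that they map $\eta$ into $\cE_N$. In either case \eqref{E:fixed} and Lemma \ref{L:class} give first $\eta\in\cE_N$ and then $\eta\in\cE_N^\infty$. The bounds and the degrees in $x$ at each step are independent of $\eps$.

Extend the coefficients smoothly across $\partial L$, compose with $\Phi^{-1}$, expand in $\eps e^{-x}$, and substitute $x=\sigma-iy$. With Sobolev's inequality this gives \eqref{E:cyl}. The choice of extension does not matter, since $Y$ lies within $O(e^{-x})$ of $Z$. Over compact subsets of $L$ such an expansion is unique. Applying $\db$ gives $\db\psi_{\lambda k}=0$ on $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}, part (ii)]
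Take $\chi_0\in C_c^\infty(B_0)$ equal to $1$ near $q$. For $f\in L^2(\Omega)$ and $h=P_\Omega f$, H\"ormander's theorem gives $f-h=\db^*U$ with $\|U\|\le C\|f\|$. Testing against $\chi_0g$ with $g\in A^2(\Omega\cap B_0)$, we find
\begin{equation}\label{E:local}
h|_{\Omega\cap B_0}=P_{\Omega\cap B_0}(\chi_0f+f'),\qquad f'=(1-\chi_0)h-\langle U,\db\chi_0\rangle .
\end{equation}
Here $\|f'\|\le C\|f\|$, and $f'$ vanishes in a fixed neighborhood of $q$.

Now $K_\Omega(\cdot,\zeta)$ is the projection of a radial bump function centered at $\zeta$. For small $\eps$, Proposition \ref{P:exp} applies to the right side of \eqref{E:local}. Dividing by the Jacobian turns \eqref{E:cyl} into \eqref{E:main}. The coefficients on $L$ are unique and depend boundedly on $f$, so they inherit antiholomorphy in $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}, part (iii)]
Let $\lambda_0\in\Sigma_+$. By antiholomorphy it suffices to rule out that the $\lambda_0$-term vanishes for every $\zeta$. If it does, then it vanishes for $P_\Omega f$ whenever $f\in C_c^\infty(\Omega)$.

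Choose $f_0=\beta(x)\phi_0(\ell)\in C_c^\infty(Z\cap\{x<0\})$ with $\hat\beta(\lambda_0)\ne0$ and with $\phi_0$ outside the kernel of the leading Laurent coefficient of $\Pi$ at $\lambda_0$. By the residue computation in Lemma \ref{L:class}, $Pf_0$ has a nonzero $\lambda_0$-term.

For small $\eps$ we have $f_0\in C_c^\infty(Y_\eps)$. Transfer $f_0$ to $\Omega$, project, and transfer back. By \eqref{E:local} the result is $h_\eps=P_{Y_\eps}(f_0+f'_\eps)$, where $f'_\eps$ is bounded in $L^2$ and supported in $x\le\log\eps+C$. Let $h,u$ be weak limits of $h_\eps,u_\eps$ along a sequence $\eps\to0$. Then $h\in A^2(Z)$ and $(f_0-h,\psi)_Z=(u,\db\psi)_Z$ for $\psi\in C_c^\infty(\CC^n)$. By density in the graph norm, $h=Pf_0$. The bounds in Proposition \ref{P:exp} are uniform, so we may pass to the limit in \eqref{E:cyl}. Thus $Pf_0$ has no $\lambda_0$-term, a contradiction.
\end{proof}

\section{Estimates along the edge}\label{S:est}

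We round the corner and apply the commutator method of Kohn and Nirenberg \cite{KN}, using only vector fields tangent to every rounding. Write $\cD=\db\oplus\db^*$. On a smoothly bounded pseudoconvex open set, smooth $(0,1)$-forms $v$ in the domain of $\db^*$ satisfy
\begin{equation}\label{E:MKH}
\sum_{j,k}\Big\|\frac{\partial v_j}{\partial\bar z_k}\Big\|^2\le\|\cD v\|^2,\qquad
\int\sum_{j,k}b_{j\bar k}v_j\bar v_k\le e\,\|\cD v\|^2
\end{equation}
for every smooth plurisubharmonic $b$ with $0\le b\le1$; see \cite[Ch.~2]{St}.

\begin{lem}\label{L:apriori}
Let $G$ be a smoothly bounded open set with plurisubharmonic defining function $\varrho$, and let $B$ be a ball. Suppose that $G\cap B=\{\varrho<0\}\cap B$ and that on $\overline B$
\begin{gather*}
\varrho=\Theta(r_1,\dots,r_k),\qquad \partial r_1\wedge\dots\wedge\partial r_k\ne0,\\
|d\varrho|\le C_0,\qquad i\partial\db\varrho+i\partial\varrho\wedge\db\varrho\ge\omega/C_0,
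\end{gather*}
with $\Theta$ and the $r_j$ smooth. Let $X_1,X_2,\dots$ be finitely many real fields spanning the common kernel of the $dr_j$ on $\overline B$. Let $u$ be a $(0,1)$-form, smooth on $\overline G$ and in the domain of $\db^*$, with $\db u=0$ and $\db\db^*u=0$ on $G\cap B$. Then for every product $X^I$ and multi-index $\alpha$,
\[
\|X^Iu\|_{G\cap\frac12B}+\|\partial^\alpha\db^*u\|_{G\cap\frac12B}\le C\|u\|_{G\cap B}.
\]
The constant depends on $I,\alpha,B,C_0$, on bounds for derivatives of the $r_j$ and $X_i$, and on lower bounds in the independence and spanning conditions. It does not otherwise depend on $\Theta$.
\end{lem}

\begin{proof}
Complete the $\partial r_j$ to a frame, and let scalar operators act on $(0,1)$-forms through the contractions $u^j$ with this frame. The boundary condition reads $\sum_{j\le k}\Theta_j(r)u^j=0$. The $X_i$ annihilate $\varrho$ and the $\Theta_j(r)$. So they preserve this condition and can be integrated by parts. Since the $\db r_j$ are independent, the $X_i$ and the $\db_j=\partial/\partial\bar z_j$ span all complex vector fields.

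With norms taken over $G\cap sB$, put $E_{-1}=0$ and
\begin{gather*}
M_m(s)=\sum_{|I|\le m}\|X^Iu\|,\\
E_m(s)=M_m(s)+\sum_{|I|\le m}\Big(\|\cD X^Iu\|+\sum_j\|\db_jX^Iu\|\Big).
\end{gather*}
Let $\frac12\le s<s+2d\le\frac34$. Take a standard cutoff $\beta$ between $sB$ and $(s+d)B$, and put $A=\beta X^I$ and $v=Au$, where $|I|\le m$. By the spanning property, $[\cD,A]$ is a sum of terms $c\,\db_jX^J$ with $|J|<m$ and $cX^J$ with $|J|\le m$. Similarly $[A^*,\cD]$ is a sum of terms $X^Jc\,\db_j$ with $|J|<m$ and $X^Jc$ with $|J|\le m$. The matrices $c$ are $O(d^{-C})$. For the same reason $\|X^I\cD u\|\le CE_m$.

The hypothesis on $u$ gives $(\cD u,\cD A^*v)=0$, so
\[
\|\cD v\|^2=([\cD,A]u,\cD v)+(\cD u,[A^*,\cD]v).
\]
In the last term move $X^J$ onto $\cD u$. By \eqref{E:MKH}, $\|\db_jv\|\le C(\|\cD v\|+\|v\|)$. Therefore
\[
\|\cD v\|^2\le Cd^{-C}\big((E_{m-1}+M_m)\|\cD v\|+E_mM_m\big),
\]
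with $E$ and $M$ evaluated at $s+d$. It follows that
\begin{equation}\label{E:energy}
E_m(s)^2\le Cd^{-C}\big(E_mM_m+E_{m-1}^2\big)(s+d).
\end{equation}

For $0<\gamma\le1$, \eqref{E:MKH} with $b=e^{\varrho/\gamma}$ gives $\int_{\varrho>-\gamma}|v|^2\le C\gamma\|\cD v\|^2$. Points of $\frac34B$ with $\varrho\le-\gamma$ are at distance at least $c\gamma$ from $\partial(G\cap B)$, and $u$ is harmonic in $G\cap B$. Hence
\[
M_m(s+d)\le C\gamma^{1/2}d^{-1}E_m(s+2d)+C\gamma^{-m}\|u\|_{G\cap B}.
\]
Insert this in \eqref{E:energy}, with $\gamma$ a small multiple of a high power of $d$:
\[
E_m(s)\le\tfrac12E_m(s+2d)+Cd^{-C}\big(\|u\|_{G\cap B}+E_{m-1}(s+2d)\big).
\]
Iterate, with $d$ running through a geometric sequence of ratio close to $1$. Since $E_m$ is finite, we get $E_m(s)\le C_{s,s'}(\|u\|_{G\cap B}+E_{m-1}(s'))$ for $s<s'\le\frac34$. By induction $E_m(\frac12)\le C\|u\|_{G\cap B}$. Finally $\db^*u$ is holomorphic, so its derivatives are combinations of the $X^I\db^*u$.
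\end{proof}

\begin{proof}[Proof of Proposition \ref{P:est}]
Write $B_0=\{r_3<0\}$ with $r_3=|z|^2+|w|^2-\text{const}$. Let $\varrho_\nu$ be the regularized maximum of $r_1,r_2,r_3$ at scale $1/\nu$, plus a constant in $(1/\nu,2/\nu)$ chosen to make $0$ a regular value. The sets $G_\nu=\{\varrho_\nu<0\}$ are smooth, strictly pseudoconvex and relatively compact in $Y$, and they eventually contain each compact subset.

Choose $f_\nu\in C_c^\infty(G_\nu\cap\{x<0\})$ tending to $f$ in $L^2$. Let $u_\nu=N\db f_\nu$, where $N$ is the $\db$-Neumann operator of $G_\nu$ in the coordinates $(\sigma,t)$. By Kohn's theorem $u_\nu$ is smooth on $\overline G_\nu$. We have $\db u_\nu=0$ and $\db^*u_\nu=f_\nu-P_{G_\nu}f_\nu$. Taking $b=c(y^2+|t|^2)$ in \eqref{E:MKH} gives $\|u_\nu\|\le C\|f_\nu\|$. Weak limits $u$ of $u_\nu$ and $h$ of $P_{G_\nu}f_\nu$ satisfy \eqref{E:coexact}. As $h$ is holomorphic, $h=P_Yf$.

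Cover $\overline Z\cap\{x\ge1\}$ by the halves of small balls in $\{x>0\}$, finitely many up to integer translation in $x$. We require each closed ball to be of one of three kinds:
\begin{itemize}
\item it lies in $Z$;
\item on it $\partial R_1\wedge\partial R_2\ne0$, and the $V_i$ annihilate both $R_j$;
\item on it one $R_j$ is strictly larger than the other, and the $V_i$ annihilate the larger.
\end{itemize}
For small $\eps_0$ the half-balls also cover $Y\cap\{x>1\}$. On balls of the first kind use interior estimates for harmonic functions.

On the other balls, translated by $s$, apply Lemma \ref{L:apriori} with $k=2$ or $k=1$ to $\eps^{-2}e^{2s}\varrho_\nu$ and $\eps^{-2}e^{2s}r_j$. The latter functions are uniformly $C^\infty$-close to translates of the $R_j$. For large $\nu$ the regularized maximum involves only the $k$ relevant functions. Its differential is a convex combination of theirs, and its complex Hessian dominates the same combination of theirs. So \eqref{E:pos} provides a uniform $C_0$. We may include the real and imaginary parts of $\Phi_*V_i$ among the $X$'s. Squaring, summing over finitely many balls, and letting $\nu\to\infty$ proves (a), since the balls have bounded overlap.

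For (b), repeat the argument for $\beta'f$ on $Z$, with $r_j=R_j$ and with the radius of $B_0$ tending to infinity with $\nu$. Use balls that miss a neighborhood of the support of $\beta'$ and whose halves cover the support of $\beta$.
\end{proof}

\section{The exponents and the failure of Condition R}\label{S:exp}

When $Q\ne0$ the operators $T(\lambda)$ are not diagonalized by monomials, and it is not evident that $\Sigma$ is nonempty. We use the remaining symmetry $\iota(y,t)=(y,-t)$. A trace twisted by $\iota$ concentrates on the fixed set $t=0$, as in \cite{AB,Lo}, and there it detects the angle $\theta$.

The operator $T(\lambda)$ preserves the even and odd parts of $\cA$. Let $m_\pm(\lambda_0)$ be the multiplicities of the two restrictions at $\lambda_0$ in the sense of \cite{GS}. These are the orders of vanishing of $\det(1-(T(\lambda)+S)^{-1}S)$ on the two parts, where $S$ has finite rank, commutes with $\iota$, and makes $T(\lambda_0)+S$ invertible. They do not depend on $S$, and multiplicities add under products.

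\begin{prop}\label{P:angle}
The set $\Sigma$ is infinite. Two nondegenerate models with the same functions $m_\pm$ have the same $|\theta|$.
\end{prop}

\begin{proof}
\emph{Step 1: a twisted trace.} Fix a small $c>0$. Over $|t|<2c$ we have $L=\{y_-(t)<y<y_+(t)\}$. The functions $y_\pm$ are even and real analytic, $\mp y_\pm$ is strictly plurisubharmonic, and
\[
y_+(0)-y_-(0)=(\pi-|\theta|)/2 .
\]
Let $\mathfrak P$ be the algebra of bounded operators $A$ on $L^2(L)$ that commute with $\iota$ and for which $1_EA1_F$ is of trace class whenever $E,F$ are at positive distance. Let $\mathfrak P_0$ be the ideal in which $1_EA$ and $A1_E$ are also of trace class for $E=\{|t|\le c'\}$, $c'<2c$.

By Proposition \ref{P:est}(b) and Plancherel's theorem,
\begin{equation}\label{E:pseudo}
\|\beta\,\Pi(i\xi)\beta'\|_{L^2\to W^m}\le C_m(1+|\xi|)^{-m}
\end{equation}
for cutoffs with disjoint supports. So $\beta\Pi_0\beta'$ has rapidly decreasing singular values. The same is true of $1_{\{|t|\le c'\}}\Pi_0$, by Cauchy's estimates. Thus $\Pi_0\in\mathfrak P_0$.

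Partition $L$ into $L_0=\{|t|<c\}$ and finitely many sets $L_i$ of diameter less than $c/2$, with indicator functions $1_i$. For $A\in\mathfrak P_0$ define
\[
\Str A=\sum_i\Tr(1_i\,\iota A\,1_i).
\]
This equals $\Tr\iota A$ when $A$ is of trace class. If $B\in\mathfrak P$, then for each $i,j$ at least one of $1_i\iota A1_j$ and $1_jB1_i$ is of trace class. Hence $\Str AB=\Str BA$.

The commutator $[y,\Pi_0]$ belongs to a Schatten class $S_p$, with $p\ge2$ an integer. Indeed, $\|\nabla\psi\|_{\{\delta>\gamma/2\}}\le C\gamma^{-1}\|\psi\|$ for $\psi\in\cA$. Poincar\'e's inequality on cubes of side $\gamma^2$ then gives $\|\delta^{1/4}\psi\|\le C\gamma^{1/4}\|\psi\|$ on a subspace of codimension $O(\gamma^{-4n})$, and Lemma \ref{L:hankel} applies.

Put
\[
\cK(\lambda)=\Pi_0\big(\Pi_0-e^{-2i\lambda y}\Pi_0e^{2i\lambda y}\big)\Pi_0\in S_p\cap\mathfrak P_0 .
\]
Then $U=1-\cK$ equals $T(\lambda)T(-\lambda)$ on $\cA$ and $1$ on $\cA^\perp$. When $U$ is invertible, $U^{-1}-\sum_{k<p}\cK^k$ is of trace class. So $U^{-1}\in\mathfrak P$ and $T(\pm\lambda)^{-1}\Pi_0\in\mathfrak P_0$. By cyclicity and \eqref{E:Pi},
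\[
g(\lambda):=\Str(U^{-1}U')=-2i\Str\big(y\Pi(\lambda)-y\Pi(-\lambda)\big).
\]

\emph{Step 2: limits of $g$.} We claim that $\Str(y\Pi_k)\to2^{1-n}y_\pm(0)$ as $k\to\pm\infty$. By \eqref{E:pseudo} only $L_0$ contributes. Take $k>0$; the other case is symmetric. Over $|t|<2c$, the norm $\|e^{ky}\psi\|$ on $\cA$ is given by the weight
\[
\mu_k(t)=\int_{y_-}^{y_+}e^{2ky}dy=\frac{e^{2ky_+(t)}}{2k}\big(1+O(e^{-c_1k})\big).
\]
Let $B_k$ be the reproducing kernel for this norm, and let $\mathcal L$ be the Levi form of $-2y_+$ at $0$. The near-diagonal expansion of \cite[\S\S2--3]{BBS} applies to $B_k$. Its only global ingredient is the solution of $\db$ with a bound independent of $k$, which H\"ormander's theorem on $Z'$ supplies in each Fourier mode. For $c$ small and $|t|<c$ it gives
\[
B_k(-t,t)\mu_k(t)=\Big(\frac k\pi\Big)^{n-1}e^{-k(2\mathcal L(t)+O(|t|^3))}\big(\det\mathcal L+O(|t|+k^{-1})\big)+O(k^{-1}).
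\]
The contribution of $L_0$ is the integral of this against $y_+(t)+O(k^{-1})$, and the claim follows on scaling $t$ by $\sqrt k$. Thus
\begin{equation}\label{E:limits}
g(ik)\to\mp i\,2^{1-n}(\pi-|\theta|)\qquad(k\in\ZZ,\ k\to\pm\infty).
\end{equation}

\emph{Step 3: determinants.} Let $\tau>0$ be small, and let $\{\beta_i\}$ be a smooth partition of unity on $\overline L$ of mesh $\tau$, permuted by $\iota$. Let $\Pi^\flat$ be the sum of the $\beta_i\Pi_0\beta_j$ for which the two supports meet each other and miss $L_0$. Then $\Pi_0-\Pi^\flat$ has rapidly decreasing singular values. Define $\cK_1$ by the formula for $\cK$ with $\Pi^\flat$ in place of every $\Pi_0$. Differentiating in $\lambda$ and using $[y,\Pi_0]\in S_p$ gives the first of the bounds
\[
\|\cK_1\|_p\le C_\tau e^{C\tau|\lambda|},\qquad s_j(\cK-\cK_1)\le C_{\tau,N}\,e^{C|\lambda|}j^{-N}.
\]
Here $s_j$ denotes singular values, $N$ is arbitrary, and $C$ is independent of $\tau$ and $N$.

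Write $E(A)=\exp\sum_{0<k<p}A^k/k$, so that $\det_p(1-A)=\det((1-A)E(A))$. Let $D_\pm(\lambda)$ be the Fredholm determinants of $(1-\cK)E(\cK_1)$ on even and odd functions. They are entire, equal $1$ at $0$, and vanish to order $m_\pm(\lambda)+m_\pm(-\lambda)$. Factor each as $\det(U(1-\cK_1)^{-1})\det_p(1-\cK_1)$ and differentiate:
\[
\frac{D_+'}{D_+}-\frac{D_-'}{D_-}=\Str\Big(U^{-1}U'+\sum_{k=0}^{p-2}\cK_1^k\cK_1'\Big)=g .
\]
The last equality holds because $\cK_1^k\cK_1'$ vanishes on $L_0$ and moves supports by only $O(\tau)$.

We next show that
\begin{equation}\label{E:growth}
\log^+|D_\pm(\lambda)|\le C_\tau e^{C\tau|\lambda|}.
\end{equation}
Fix $\lambda$ and a parity. Write $\cK=A+F$, where $\|A-\cK_1\|_1\le1$ and $F$ has rank $r\le C_\tau e^{\tau|\lambda|}$ and norm at most $C_\tau e^{C|\lambda|}$. Replacing $E(\cK_1)$ by $E(A)$ changes $\log|D_\pm|$ by $O((1+\|\cK_1\|)^p)$. So it suffices to bound at $s=1$ the entire function
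\[
\Delta(s)=\det\big((1-sA-F)E(sA)\big)=\det\big(1-F(1-sA)^{-1}\big)\det{}_p(1-sA).
\]
By Carleman's inequalities \cite[XI.9]{DS}, both $\det_p(1-sA)$ and $\det_p(1-sA)(1-sA)^{-1}$ are bounded by $\exp C(1+\|A\|_p^p)$ for $|s|=2$. By Jensen's formula, the mean of $\log^+\|(1-sA)^{-1}\|$ on this circle is $O(1+\|A\|_p^p)$. The mean of $\log^+|\Delta|$ is therefore at most $C_\tau(r+1)(1+|\lambda|+\|A\|_p^p)$. Subharmonicity gives \eqref{E:growth}.

\emph{Step 4: comparison.} Suppose a second model has the same $m_\pm$, and mark its objects with a tilde. Then $D_\pm/\tilde D_\pm=e^{\varphi_\pm}$ with $\varphi_\pm$ entire. By \eqref{E:growth} and the formulas of Jensen and Schwarz, $|\varphi_\pm'|\le C_\tau e^{C\tau|\lambda|}$. The function $g-\tilde g=\varphi_+'-\varphi_-'$ does not depend on $\tau$, so it is entire of exponential type zero. It is bounded on $i\ZZ$, hence constant by P\'olya's theorem \cite[Ch.~10]{Bo}. Its two limits in \eqref{E:limits} are opposite, so $|\theta|=|\tilde\theta|$.

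If $\Sigma$ were finite, the same argument with polynomials in place of $\tilde D_\pm$ would give $|\theta|=\pi$.
\end{proof}

Propositions \ref{P:mero} and \ref{P:angle} prove part (i) of Theorem \ref{T:main}.

\begin{lem}\label{L:cont}
Fix a nondegenerate triple $(\theta,H,Q)$ and $\lambda_0\in\CC$. The sums of $m_+$ and of $m_-$ over any sufficiently small disc about $\lambda_0$ are unchanged by small perturbations of the triple.
\end{lem}

\begin{proof}
Take a sequence of triples, indexed by $\nu$, converging to the given one. Extend functions by zero. Weak limits of elements of $\cA_\nu$ lie in $\cA$. By Lemma \ref{L:dense} and averaging in $x$, every element of $\cA$ is a strong limit of elements of $\cA_\nu$. Hence $\Pi_{0,\nu}\to\Pi_0$ strongly.

Choose $S$ as above, with $T+S$ invertible on the closed disc, and put $S_\nu=\Pi_{0,\nu}S\Pi_0\Pi_{0,\nu}$. We claim that $T_\nu+S_\nu$ is uniformly bounded below on the disc for large $\nu$. If not, there are unit vectors $\psi_\nu\in\cA_\nu$ and points $\lambda_\nu$ with $(T_\nu(\lambda_\nu)+S_\nu)\psi_\nu\to0$. Every weak limit of $\psi_\nu$ is then zero. So $S_\nu\psi_\nu\to0$, and $\delta_\nu^{1/4}\psi_\nu\to0$ by Montel's theorem. Lemma \ref{L:hankel} now gives $\|T_\nu(\lambda_\nu)\psi_\nu\|\ge\|e^{-2i\lambda_\nu y}\psi_\nu\|-o(1)$, a contradiction.

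The index is zero, so the inverses exist and converge strongly. The determinants defining $m_\pm$ therefore converge boundedly on the disc, and Hurwitz's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}, part (iv)]
Let $\mathcal X$ be the set of nondegenerate triples with $\Sigma\subset\ZZ$. By Lemma \ref{L:cont}, $\mathcal X$ is relatively closed, and $m_\pm(j)$ is locally constant on it for each integer $j$. By Proposition \ref{P:angle}, $|\theta|$ is constant on every connected subset of $\mathcal X$. So $\mathcal X$ is nowhere dense.

Now let $Q=0$ and diagonalize $H=\sum a_k|z_k|^2$. By torus invariance each monomial $t^\alpha$ is an eigenfunction of $T(\lambda)$, and $\Sigma$ is the union of the zero sets of the functions $\int_L|t^\alpha|^2e^{-2i\lambda y}$. For two balls in $\CC^2$ these are the exponents of \cite{BV}. Write $F_j(\lambda)$ for the function corresponding to $t_1^j$. For real $\xi$,
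\[
\frac1j\log F_j(ij\xi)\to\Psi(\xi)=\max_y\Big(2\xi y+\log\min\big\{\cos2y,\ a_1^{-1}\cos(\theta-2y)\big\}\Big).
\]
The logarithm of the minimum is strictly concave and has one corner. So $\Psi$ is affine on some interval, but not on any unbounded one.

Suppose that all zeros of all the $F_j$ were real. Then the functions $j^{-1}\log F_j(j\lambda)$ would be holomorphic on the upper and lower half-planes, with real parts locally bounded above. By Vitali's theorem $\Psi$ would be real analytic for $\xi>0$ and for $\xi<0$, which it is not. So $\mathcal X$ contains no triple with $Q=0$.

Outside $\mathcal X$ there is a non-integer in $\Sigma_+$, by the symmetry of $\Sigma$. By part (iii) it occurs in \eqref{E:main} for most $\zeta$. A function smooth at $q$ has an expansion with integer $\lambda$ only, so $K_\Omega(\cdot,\zeta)$ is not smooth at $q$. Since it is the projection of a test function, Condition R fails.
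\end{proof}

We do not know whether $\mathcal X$ is empty, and we have no expansion at degenerate complex tangent points.

\section{Regularity of biholomorphic maps}\label{S:map}

We shall carry regularity from the open faces to the corners by the Cartan connection. Frances \cite{Fr} used Cartan connections to study the boundary behavior of conformal embeddings, and of embeddings of Kleinian manifolds in other geometries. The point here is to bound the length of the image of a segment. Let $S$ be the unit sphere in $\CC^n$ and $G=PU(n,1)$ its CR automorphism group.

\begin{lem}\label{L:length}
Let $c:[0,s_1]\to S$, $s_1\le\eps$, satisfy $|\dot c|\ge1/C_0$ and $\|c\|_{C^{33}}\le C_0$. If $\eps\le\eps(C_0)$, then for all $g\in G$
\[
\operatorname{length}(g\circ c)\le C\big(\diam(g\circ c)+\eps\big),
\]
where $C$ depends only on $C_0$ and $n$.
\end{lem}

\begin{proof}
Up to a unitary map, $g$ is the standard involution
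\[
g(z)=a-\frac{(1-|a|^2)z'+(1-|a|^2)^{1/2}z''}{1-\langle z,a\rangle},
\]
where $z'$ is the component of $z$ along $a$ and $z''=z-z'$. We may assume that $d=1-|a|$ is small, since otherwise $g'$ is bounded. On $S$ we have $|1-\langle z,a\rangle|\ge\frac12|z-a|^2$, so $\|g'(z)\|\le Cd^{1/2}|z-a|^{-4}$.

Let $s_0$ minimize $|c(s)-a|$. Then $|c(s)-a|\ge\frac12|c(s)-c(s_0)|\ge|s-s_0|/C$. So $g\circ c$ has bounded speed outside $I=\{|s-s_0|\le d^{1/8}\}$.

On $I$, the Taylor polynomial $p$ of $c$ at $s_0$ of degree $32$ satisfies $|c-p|+|\dot c-\dot p|\le Cd^4$. The first two derivatives of $g$ are $O(d^{-3})$ on $\{|z|\le1+d/2\}$. Hence $g\circ c-g\circ p$ has bounded derivative on $I$. Each real coordinate of $g\circ p$ is a rational function of bounded degree, so it has a bounded number of intervals of monotonicity. The length of $g\circ p$ on $I$ is therefore at most $C$ times its diameter.
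\end{proof}

\begin{prop}\label{P:cr}
Let $M,M'\subset\CC^n$ be smooth strictly pseudoconvex hypersurfaces. Let $U\subset M$ be open and convex in a chart about a point $q\in\overline U\cap M$. Suppose that $f:U\to M'$ is a smooth local CR diffeomorphism with a limit $q'\in M'$ at $q$. Then all derivatives of $f$ are bounded on the intersection of $U$ with some neighborhood of $q$.
\end{prop}

\begin{proof}
Let $G_o$ be the stabilizer of a point $o\in S$. By \cite{CM}, each of $M,M'$ carries a principal $G_o$-bundle with a Cartan connection, and CR diffeomorphisms lift to bundle maps preserving the connections. Sections near $q,q'$ give smooth one-forms $\alpha,\alpha'$ with values in the Lie algebra of $G$. The maps $v\mapsto\alpha(v)\cdot o$ and $v\mapsto\alpha'(v)\cdot o$ are isomorphisms onto $T_oS$. The lift of $f$ is a map $b:U\to G_o$ with
\begin{equation}\label{E:cartan}
db=b\,\alpha-(f^*\alpha')\,b .
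\end{equation}
We work in fixed charts. The constants below depend only on $\alpha$ and $\alpha'$.

Intersect $U$ with a small ball about $q$, so that $U$ and $f(U)$ have diameter less than $\eps$. Fix $p_0\in U$, and let $\gamma$ be a unit speed segment in $U$ starting at $p_0$. Put $\tilde\gamma=f\circ\gamma$ and solve
\[
\dot D=D\,\alpha(\dot\gamma),\qquad \dot{\tilde D}=\tilde D\,\alpha'(\dot{\tilde\gamma}),\qquad D(0)=\tilde D(0)=1.
\]
By \eqref{E:cartan},
\begin{equation}\label{E:develop}
\tilde D(s)\,b(\gamma(s))=b(p_0)\,D(s).
\end{equation}
So the curves $c=D\cdot o$ and $\tilde c=\tilde D\cdot o$ satisfy $\tilde c=b(p_0)\circ c$. The curve $c$ satisfies the hypotheses of Lemma \ref{L:length}.

Let $l$ be small, and suppose that $\tilde\gamma$ has length at least $l$. Shorten $\gamma$ so that this length equals $l$. Then $\tilde D=1+O(l)$, and $\dot{\tilde c}=(A+O(l))\dot{\tilde\gamma}$, where $A$ is the linear map $v\mapsto\alpha'_{f(p_0)}(v)\cdot o$. Hence $\tilde c$ has length at least $l/C$ and diameter at most $C(\eps+l^2)$. Lemma \ref{L:length} gives $l\le C(\eps+l^2)$. This is false if we choose first $l$ and then $\eps$ small enough.

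Thus every $\tilde\gamma$ has length less than $l$. By \eqref{E:develop} and convexity, $b(U)$ is relatively compact in $G_o$. Now \eqref{E:cartan} implies $(f^*\alpha')\cdot o=(b\alpha b^{-1})\cdot o$. So both $df$ and $db$ are smooth functions of the point and of the values of $f$ and $b$. Repeated differentiation bounds all derivatives.
\end{proof}

Let $F:\Omega\to\Omega'$ be as in Theorem \ref{T:map}. By Range's theorem \cite{Ra}, $F$ extends to a homeomorphism of the closures. Call a boundary point \emph{smooth} if it lies on only one face. The next lemma is a scaling argument in the manner of Pinchuk \cite{Pi}.

\begin{lem}\label{L:faces}
$F$ maps smooth boundary points to smooth boundary points.
\end{lem}

\begin{proof}
Suppose that $p$ is smooth and $p'=F(p)$ is not. Points lying on exactly two faces, with $\partial r'_1\wedge\partial r'_2\ne0$, are dense among the nonsmooth points: otherwise a face would contain a complex hypersurface. Since smooth points form an open set, we may assume that $p'$ is such a point.

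The Levi polynomials give coordinates $(w_1,w_2,z)$ at $p'$ in which $r'_j=-\Re w_j+O(|w|^2+|z|^2)$ and $\Re w_j>0$ on $\Omega'\cap U'$, for some neighborhood $U'$. Let $\kappa$ be the Cayley map of the unit disc $\mathbb D$ onto the right half-plane, and fix $\varrho<1$. For small $\eps$ the map
\[
j(\tau)=(\eps\kappa(\tau_1),\eps\kappa(\tau_2),0)
\]
sends $\varrho\mathbb D^2$ into $\Omega'$. It has the left inverse $k=(\kappa^{-1}(w_1/\eps),\kappa^{-1}(w_2/\eps))$, which maps $\Omega'\cap U'$ to $\mathbb D^2$.

Choose a smooth strictly pseudoconvex domain $D\subset\Omega$ that agrees with $\Omega$ near $p$ and has $F(D)\subset U'$. The squeezing function of $D$ tends to $1$ at the boundary \cite{DGZ}. So for small $\eps$ there is an injective holomorphic map $\varphi$ of $D$ into the unit ball $\mathbb B$ with $\varphi(F^{-1}j(0))=0$ and $\varphi(D)\supset\varrho\mathbb B$. Apply the Schwarz lemma to $\varphi F^{-1}j$ and to $kF\varphi^{-1}$. The derivative $A$ of the first map at $0$ satisfies
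\[
\varrho\max|\tau_i|\le|A\tau|\le\varrho^{-1}\max|\tau_i| .
\]
The parallelogram law for $Ae_1,Ae_2$ gives $4\varrho^2\le2\varrho^{-2}$, which is false for $\varrho$ near $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:map}]
By Lemma \ref{L:faces}, applied to $F$ and $F^{-1}$, the smooth parts of the boundaries correspond. The local form of Fefferman's theorem \cite{PK,Fo1} says that a biholomorphic map extending to a homeomorphism between smooth strictly pseudoconvex boundary pieces is smooth up to them. So $F$ and $F^{-1}$ are smooth up to the open faces.

Near any boundary point, an open face has the form $\{r_1=0,\ r_2<0,\dots,r_k<0\}$. This is convex in a chart on $\{r_1=0\}$ having $r_2,\dots,r_k$ among its coordinates. Being connected, it is mapped into a single face of $\Omega'$. By Proposition \ref{P:cr} and compactness, all tangential derivatives of $F$ are bounded on the open faces. By the Cauchy--Riemann equations, so are all the $\partial^\alpha F$.

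It remains to pass to the interior. Suppose that a component $g$ of $\partial^\alpha F$ is bounded on $\Omega$, and let $M$ bound $|\partial g/\partial z_j|$ on the open faces. By Sard's theorem, almost every complex line parallel to the $z_j$-axis is transversal to all faces and corners. Such a line meets $\Omega$ in finitely many planar domains with piecewise smooth boundary.

On such a domain $g$ has limits along both arcs at each corner. By Lindel\"of's theorem these limits agree, and $g$ is continuous on the closure. Its boundary values are Lipschitz. A function holomorphic on a bounded planar domain, continuous on the closure and Lipschitz on the boundary is Lipschitz throughout \cite{GHH}. So $\partial g/\partial z_j$ is bounded on the slice, and the maximum principle, with the corners as exceptional points, bounds it by $M$. By continuity $|\partial g/\partial z_j|\le M$ on all of $\Omega$.

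By induction all derivatives of $F$ are bounded. Since $\Omega$ is Lipschitz, $F\in C^\infty(\overline\Omega)$. The same argument applies to $F^{-1}$.
\end{proof}

\end{document}
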